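\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\divH}{\mathrm{div}_H}
\numberwithin{equation}{section}

\title[Navier--Stokes equations without vertical viscosity]{The Three Dimensional Navier--Stokes Equations without Vertical Viscosity in $L^p$-spaces: Kato's Theorem and the Ladyzhenskaya--Prodi--Serrin Criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article extends the classical $L^p$-regularity theory of the three dimensional Navier--Stokes equations to the case of vanishing vertical viscosity. It is shown that a strong solution on $\R^3$ is global if its initial value is small in $L^3$ compared with the horizontal viscosity, however large its vertical derivatives are. Moreover, the Ladyzhenskaya--Prodi--Serrin criterion holds for $3<p\le\infty$, and Leray's blow-up rates hold for $3<p<\infty$. In thin periodic layers, global solutions are obtained for large data under an explicit condition on the $L^2$- and $L^4$-norms. The proof adapts the a priori estimates for the primitive equations and combines them with a Gaussian bound for the horizontal velocity.
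\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
In geophysical flows, turbulent mixing is much stronger in the horizontal directions than in the vertical one. The standard model for this situation is the Navier--Stokes system with a vertical viscosity $\nu$ which is very small or equal to zero. After normalizing the horizontal viscosity to one, it reads
\begin{equation}\label{NS}
\begin{aligned}
\partial_tu+u\cdot\nabla u-\Delta_Hu-\nu\partial_z^2u+\nabla\pi&=0 &&\text{in }\Omega\times(0,T),\\
\mathrm{div}\,u&=0&&\text{in }\Omega\times(0,T),\\
u(0)&=a.
\end{aligned}
\end{equation}
Here $\nu\ge0$, and $\Omega$ is either $\R^3$ or the periodic layer $\Omega_h=\R^2\times(\R/h\Z)$ of thickness $h>0$. We write $u=(v,w)$, where $v=(v_1,v_2)$ is the horizontal velocity, and $\pi$ is the pressure. The operators $\nabla_H$, $\divH$ and $\Delta_H$ act on the horizontal variables $(x,y)$.

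For $\nu=1$ and $\Omega=\R^3$, the following three results are at the basis of the regularity theory. Let $T^*$ be the life span of a strong solution, and let $2/q+3/p=1$ with $p>3$.
\begin{itemize}
\item[(i)] If $\|a\|_{L^3}$ is small, then $T^*=\infty$ (Kato \cite{Kat84}, extending Fujita and Kato \cite{FuKa64}).
\item[(ii)] If $T^*<\infty$, then $u\notin L^q(0,T^*;L^p)$ (Ladyzhenskaya \cite{Lad67}, Prodi \cite{Pro59}, Serrin \cite{Ser62}).
\item[(iii)] If $T^*<\infty$, then $\|u(t)\|_{L^p}\ge c_p(T^*-t)^{-1/q}$ (Leray \cite{Ler34}).
\end{itemize}
Their proofs use parabolic smoothing in all three directions, and the constants they produce degenerate as $\nu\to0$.

The study of the case $\nu=0$ was begun by Chemin, Desjardins, Gallagher and Grenier \cite{CDGG00}. They constructed local solutions for data with $s>1/2$ vertical derivatives in $L^2$, and global solutions for data which are small in this class. Uniqueness for all $s>1/2$ is due to Iftimie \cite{Ift02}. Paicu \cite{Pai05} reached the scaling invariant Besov space $\mathcal B^{0,1/2}$, and Chemin and Zhang \cite{ChZh07} allowed negative horizontal regularity. Paicu and Zhang \cite{PaZh11} showed that the vertical component of $a$ may be large in these spaces. Liu, Paicu and Zhang \cite{LPZ20} obtained global solutions if $|\nabla_H|^{-1}\partial_za$ is small in $\mathcal B^{0,1/2}$, in dependence on the size of $a$.

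Each of these conditions controls at least half a vertical derivative of the initial value. The reason is visible in data of the form
\begin{equation}\label{thin}
a^\ve(x,y,z)=\big(v_0(x,y,z/\ve),\ \ve w_0(x,y,z/\ve)\big).
\end{equation}
They tend to zero in $L^p(\R^3)$ for every finite $p$. For $\nu=0$, however, the nonlinear term is as strong compared with the viscous term as it is for the profile $(v_0,w_0)$, which may be arbitrarily large. Thus (i) becomes a {\it large data} problem. To our knowledge, it has remained open whether (i), or (ii) and (iii) for any finite $p$, hold for $\nu=0$.

The scaling \eqref{thin} is the one that leads to the primitive equations, for which large data are well understood. Cao and Titi \cite{CaTi07} proved their global strong well-posedness by separating the vertical mean of $v$, which carries the pressure, from the fluctuation. Hieber and Kashiwabara \cite{HiKa16} developed an $L^p$-theory. They closed the a priori bounds by coupling an $L^4$-estimate for the velocity with $L^2$-estimates for $\nabla_H\pi$ and $\partial_zv$; see also \cite{Kas26}. The case of horizontal viscosity alone was settled by Cao, Li and Titi \cite{CLT16,CLT17}. For recent results on partial dissipation we refer to \cite{LiTa26,WaZi26}.

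We prove here that {\it (i), (ii) and, for $p<\infty$, also (iii) hold for all $\nu\ge0$, with constants independent of $\nu$}. In particular, there is an absolute constant $\ve_0>0$ such that every divergence free $a\in H^2(\R^3)^3$ with
\[
\|a\|_{L^3(\R^3)}\le\ve_0
\]
generates a unique, global strong solution of \eqref{NS}. No restriction is placed on the size of any derivative of $a$. On the layer $\Omega_h$ the same conclusion holds provided
\begin{equation}\label{layer}
h\,\|a\|_{L^4(\Omega_h)}^4\exp\big(C_0h^{-2}\|a\|_{L^2(\Omega_h)}^4\big)\le\ve_0 .
\end{equation}
The precise statement is Theorem \ref{main}.

The proof has two parts. The first one transfers the scheme of \cite[Section 6]{HiKa16} to \eqref{NS}. There, the dissipation in the $L^4$-estimate dominates the pressure gradient, and the pressure can be bounded uniformly in $z$ because it is a vertical average. We split the Navier--Stokes pressure as $\pi=\pi_1+\pi_2$. At each horizontal frequency, $\pi_1$ is a vertical average of the two dimensional pressure of $v$, while $\pi_2$ is generated by $v\cdot\nabla_Hw$. The {\it full} gradients of $\pi_1$, $\pi_2$ and $w^2$ are controlled by the {\it horizontal} dissipation. Under each of our hypotheses this leads to a bound for $u$ in $L^\infty(L^4)$, and then in $L^\infty(L^m)$ for all finite $m$.

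For $\nu=0$ these bounds do not yet control $\partial_zu$. As in the work of Cao and Wu \cite{CaWu13} and of Cao, Li and Titi \cite{CLT16}, a logarithmic Gronwall argument applies once the distribution function of $v$ has Gaussian decay. For the primitive equations this decay rests on the fact that the pressure depends on two variables only. In our situation $\pi_1$ is an $H^1$-function of three variables, which is half a derivative short of being bounded.

The second part of the proof overcomes this difficulty. For each $\xi\in\R^2$ we subtract from $v$ the linear response to the force $-\nabla_H\pi_1$, computed in a frame that moves with velocity $\alpha(t)\xi$. The error is proportional to $v-\alpha\xi$ rather than to $v$. We then write $e^{|v|^2/2\alpha}$ as a Gaussian superposition of the exponentials $e^{\xi\cdot v}$. This superposition concentrates on those $\xi$ for which $v-\alpha\xi$ is small compared with $v$. Removing a rough term by an auxiliary parabolic equation is an old device, see e.g.\ Zvonkin \cite{Zvo74}. Here it is applied in all frames simultaneously.

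We close with a comment on thin layers. Solutions of \eqref{NS} with data \eqref{thin} and $\ve=h$ have been studied in connection with the hydrostatic limit by Li and Titi \cite{LiTi19}, by Li, Titi and Yuan \cite{LTY22}, and in \cite{FGHHKW23}. These works compare $u$ with a solution of the primitive equations, so that derivatives of the profile enter their estimates. Condition \eqref{layer} involves only the $L^2$- and $L^4$-norms of the profile, includes $\nu=0$, and gives existence for all times.

\section{Preliminaries}\label{sec2}
We write $\Delta_\nu=\Delta_H+\nu\partial_z^2$ and denote the Fourier variable by $k=(k_H,k_3)$. Integrals without a specified domain are taken over $\Omega$. The norm of $L^r(\Omega)$ is $\|\cdot\|_r$, and
\[
\|f\|_{s,r}:=\big\|\,\|f(\cdot,z)\|_{L^r(\R^2)}\big\|_{L^s_z}.
\]
For $\Omega=\R^3$ we put $h^{-1}:=0$. Constants never depend on $\nu$.

By a {\it strong solution} on $[0,T)$ we mean a function $u$ with
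\[
u\in L^\infty(0,T';H^2(\Omega)^3),\qquad \partial_tu\in L^\infty(0,T';L^2(\Omega)^3),\qquad T'<T,
\]
which satisfies \eqref{NS} with $\pi=\sum_{i,j=1}^3R_{ij}(u_iu_j)$, where $R_{ij}:=(-\Delta)^{-1}\partial_i\partial_j$. Such a solution is bounded on $\Omega\times[0,T']$. It is continuous in time with values in $H^1$ and in $L^m$, $m\ge2$, and weakly continuous with values in $H^2$. Moreover,
\begin{equation}\label{energy}
\|u(t)\|_2^2+2\int_0^t\|\nabla_Hu\|_2^2\,ds\le\|a\|_2^2 .
\end{equation}
Since $\partial_zw=-\divH v$, we have
\begin{equation}\label{gradw}
|\nabla w|\le C|\nabla_Hu|,\qquad |\nabla^2w|\le C|\nabla_H\nabla u|.
\end{equation}

The following anisotropic inequalities are used throughout.

\begin{lemma}\label{aniso}
Let $f\in H^1(\Omega)$.\\
a) For $2\le r<\infty$ we have $\|f\|_{2,r}\le C\|f\|_2^{2/r}\|\nabla_Hf\|_2^{1-2/r}$.\\
b) For $1<r<\infty$ and $\eta>0$ we have
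\[
\int|V||f|^2\le C\|V\|_{\infty,r}\|f\|_2^{2-2/r}\|\nabla_Hf\|_2^{2/r}
\le\eta\|\nabla_Hf\|_2^2+C_\eta\|V\|_{\infty,r}^{r/(r-1)}\|f\|_2^2 .
\]
c) For $2\le r<\infty$ we have
\[
\|f\|_{\infty,r}^r\le\int|f|^{r-1}\big(r|\partial_zf|+h^{-1}|f|\big)\le\|f\|_{2r-2}^{r-1}\big(r\|\partial_zf\|_2+h^{-1}\|f\|_2\big).
\]
The constants do not depend on $h$.
\end{lemma}

\begin{proof}
For a), apply the two dimensional Gagliardo--Nirenberg inequality for fixed $z$, and then H\"older's inequality in $z$. The integral in b) is at most $\|V\|_{\infty,r}\|f\|_{2,2r/(r-1)}^2$, so b) follows from a) and Young's inequality. For c), apply the fundamental theorem of calculus to $z\mapsto\|f(\cdot,z)\|_{L^r(\R^2)}^r$.
\end{proof}

Combining c) for $r=4$ with Sobolev's inequality, we obtain
\begin{equation}\label{trace}
\|f\|_{\infty,4}\le C\|\nabla f\|_2\ \text{ on }\R^3,\qquad \|f\|_{\infty,4}\le C_h\|f\|_{H^1}\ \text{ on }\Omega_h .
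\end{equation}

We also need two classical linear estimates. First, the operators $R_{ij}$ are bounded on $L^r(\Omega)$ for $1<r<\infty$, with norm at most one for $r=2$. Second,
\begin{equation}\label{maxreg}
\Big\|\nabla_H\int_0^te^{(t-\tau)\Delta_\nu}\divH F(\tau)\,d\tau\Big\|_{L^s(0,T;L^r)}\le C\|F\|_{L^s(0,T;L^r)},\qquad 1<r,s<\infty .
\end{equation}
For $\Omega=\R^3$ and $\nu=1$ this is the maximal regularity of the heat equation, see e.g.\ \cite{HiPr97}. A dilation in $z$ gives the same constant for every $\nu>0$, and the case $\nu=0$ follows by passing to the limit. On $\Omega_h$ we use \eqref{maxreg} only for $r=s$. Both estimates are then Fourier multiplier bounds, and they carry over from $\R^3$ by transference \cite{deL65}.

\section{The pressure in the $L^p$-setting}\label{sec3}
In this section $u=(v,w)\in H^2(\Omega)^3$ is a fixed divergence free field, and the indices $i,j$ take the values $1,2$. We define
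\begin{equation}\label{split}
\begin{gathered}
\pi_1:=\sum_{i,j}R_{ij}(v_iv_j),\qquad \pi_2:=2\sum_jR_{3j}(wv_j)+R_{33}(w^2),\\
S_i:=\sum_j\big(R_{3j}(v_iv_j)-2R_{ij}(wv_j)\big)-R_{i3}(w^2).
\end{gathered}
\end{equation}
Thus $\pi=\pi_1+\pi_2$. These functions and $w^2$ satisfy the same estimates, and we collect them in the vector
\[
\Pi:=(\pi_1,\pi_2,S_1,S_2,w^2).
\]

\begin{remark}
Let $\Omega=\R^3$, and let $P(\cdot,z)=(-\Delta_H)^{-1}\divH\divH(v\otimes v)(\cdot,z)$ be the two dimensional pressure of the slice at height $z$. Taking the Fourier transform in $(x,y)$ only, we find
\[
\hat\pi_1(k_H,z)=\frac{|k_H|}2\int_\R e^{-|k_H||z-\zeta|}\hat P(k_H,\zeta)\,d\zeta .
\]
Hence $\pi_1$ is the average of $P$ over the height $1/|k_H|$. In the primitive equations, the corresponding average is taken over the whole layer.
\end{remark}

\begin{proposition}\label{pressure}
a) The following identities hold:
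\begin{gather*}
\pi_2=2(-\Delta)^{-1}\partial_z(v\cdot\nabla_Hw),\qquad \partial_z\pi=\divH S-2v\cdot\nabla_Hw,\\
u\cdot\nabla w+\partial_z\pi=\divH(S-wv).
\end{gather*}
b) For $1<r<\infty$ we have $\|\Pi\|_r\le C\|u\|_{2r}^2$ and $\|\nabla\Pi\|_r\le C\big\||u||\nabla_Hu|\big\|_r$. For $r=2$ the constants are independent of $h$.\\
c) For $m>2$ and $\lambda>0$ there is a decomposition $\Pi=\Pi^\flat+\Pi^\sharp$ such that
\[
\|\Pi^\flat\|_m\le C\lambda\|u\|_m,\qquad\|\Pi^\sharp\|_{m/2}\le C\|u\|_m^2,\qquad
\|\nabla\Pi^\sharp\|_2^2\le C\int_{\{|u|>\lambda\}}|u|^2|\nabla_Hu|^2 .
\]
d) On $\Omega_h$ we have, with $C$ independent of $h$,
\[
\|\Pi\|_{\infty,2}\le Ch^{-1}\|u\|_2\|\nabla_Hu\|_2+Ch^{1/2}\big\||u||\nabla_Hu|\big\|_2 .
\]
\end{proposition}

\begin{proof}
a) Incompressibility gives $2v\cdot\nabla_Hw=2\divH(wv)+\partial_z(w^2)$, and this proves the first identity. Comparing Fourier symbols in \eqref{split}, we find $\partial_z\pi-\divH S=-2\divH(wv)-\partial_z(w^2)$, which is the second one. Adding $u\cdot\nabla w=\divH(wv)+\partial_z(w^2)$ yields the third.

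b) Let $\vp$ stand for any of the products $v_iv_j$, $wv_j$, $w^2$. The first bound follows from $|\vp|\le|u|^2$. Every term in \eqref{split} has the form $R_{ln}\vp$, where the index $n$ is horizontal or $\vp=w^2$. In both cases $|\partial_n\vp|\le C|u||\nabla_Hu|$, by \eqref{gradw}. Since $\partial_\mu R_{ln}\vp=R_{l\mu}\partial_n\vp$ for $\mu=1,2,3$, the second bound follows.

c) Write $\vp=\vp^\flat+\vp^\sharp$ with $\vp^\sharp:=\mathrm{sgn}(\vp)(|\vp|-\lambda^2)_+$, and split $\Pi$ accordingly. Then $|\vp^\flat|\le\lambda|u|$, $|\vp^\sharp|\le|u|^2$ and $|\partial_n\vp^\sharp|\le|\partial_n\vp|\,1_{\{|u|>\lambda\}}$. We conclude as in b).

d) Denote the vertical mean by a bar. The function $\bar\Pi$ is obtained from the functions $\bar\vp$ by bounded Fourier multipliers on $\R^2$. By Minkowski's inequality and Lemma \ref{aniso}a),
\[
\|\bar\Pi\|_{L^2(\R^2)}\le Ch^{-1}\|u\|_{2,4}^2\le Ch^{-1}\|u\|_2\|\nabla_Hu\|_2 .
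\]
The fluctuation satisfies $\|\Pi-\bar\Pi\|_{\infty,2}\le h^{1/2}\|\partial_z\Pi\|_2$, and b) applies.
\end{proof}

\section{Local well-posedness}\label{sec4}
The local theory of \eqref{NS} is well known, see \cite{CDGG00,Ift02}. We include a short proof of the version needed below.

\begin{proposition}\label{local}
Let $\nu\ge0$ and let $a\in H^2(\Omega)^3$ be divergence free. Then \eqref{NS} has a unique strong solution on a maximal interval $[0,T^*)$. It satisfies
\begin{align}
\frac{d}{dt}\|\partial_zu\|_2^2+\|\nabla_H\partial_zu\|_2^2&\le C\int|u|^2|\partial_zu|^2,\label{dz}\\
\frac{d}{dt}\|u\|_{H^1}^2+\|\nabla_Hu\|_{H^1}^2&\le C\int|u|^2|\nabla u|^2.\label{H1}
\end{align}
If $T\le T^*$ is finite and $B:=\int_0^T\|u\|_{\infty,4}^4\,dt<\infty$, then $T<T^*$, and $\sup_{t\le T}\|u(t)\|_{H^2}$ is bounded in terms of $B$, $T$, $\|a\|_{H^2}$ and $\Omega$. The same holds with $B:=\int_0^T\|u\|_\infty^2\,dt$.
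\end{proposition}

\begin{proof}
Testing \eqref{NS} with $-\partial_z^2u$, we obtain the nonlinear terms
\[
-\int(\partial_zv\cdot\nabla_Hu)\cdot\partial_zu+\int\divH v\,|\partial_zu|^2 .
\]
After a horizontal integration by parts they are bounded by $C\int|u||\partial_zu||\nabla_H\partial_zu|$, which gives \eqref{dz}. Testing also with $u-\Delta_Hu$ gives \eqref{H1}. Put $X_j:=\|u\|_{H^j}^2$ and $J_j:=\|\nabla_Hu\|_{H^j}^2$. By Lemma \ref{aniso}b) with $r=2$ and by \eqref{trace},
\begin{equation}\label{X1}
X_1'+\tfrac12J_1\le C\|u\|_{\infty,4}^4X_1\le CX_1^3 .
\end{equation}

Consider now the Friedrichs approximations, obtained by truncating the data and the nonlinear term to $|k|\le N$. They are smooth and satisfy \eqref{X1}. By \eqref{gradw} and Lemma \ref{aniso}, the nonlinear terms in the energy estimate for their second derivatives are bounded by a constant times
\begin{align*}
&\int|\nabla_Hu||\nabla^2u|^2+\int|\nabla u||\nabla_H\nabla u||\nabla^2u|\\
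&\qquad\le\|\nabla_Hu\|_{\infty,2}\|\nabla^2u\|_{2,4}^2+\|\nabla u\|_{2,4}\|\nabla_H\nabla u\|_{\infty,2}\|\nabla^2u\|_{2,4}\le C(J_1X_2J_2)^{1/2}.
\end{align*}
Hence $X_2'\le C(J_1+X_1^2)X_2$. The approximations are therefore bounded in $H^2$ on a time interval whose length depends only on $\|a\|_{H^1}$ and $\Omega$. The Aubin--Lions lemma yields a strong solution on this interval.

If $U$ is the difference of two strong solutions, one of which is $u$, then
\begin{equation}\label{diff}
\frac12\frac d{dt}\|U\|_2^2+\|\nabla_HU\|_2^2\le\int|\nabla u||U|^2\le\|\nabla_HU\|_2^2+C\|u\|_{H^2}^2\|U\|_2^2
\end{equation}
by Lemma \ref{aniso}. This proves uniqueness. Finally, if $B<\infty$, then $X_1$ is bounded on $[0,T)$ by \eqref{X1} or \eqref{H1}. Finitely many applications of the local result then give the last assertions.
\end{proof}

\section{$L^p$- a priori bounds}\label{sec5}
From now on $u$ denotes the solution given by Proposition \ref{local}. For $m\ge3$ we set
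\[
E_m:=\|u\|_m^m,\qquad D_m:=\int|u|^{m-2}|\nabla_Hu|^2 .
\]
Since $\|\nabla_H|u|^{m/2}\|_2^2\le CD_m$, Lemma \ref{aniso} applied to $f=|u|^{m/2}$ gives
\begin{align}
\|u\|_{m,c}^m&\le CE_m^{m/c}D_m^{1-m/c},&& m\le c<\infty,\label{umc}\\
\int w^2|u|^m&\le C\|w\|_{\infty,n}^2E_m^{1-2/n}D_m^{2/n},&&2<n<\infty.\label{wterm}
\end{align}

\begin{lemma}\label{basic}
a) For $m\ge3$ we have
\[
E_m'+D_m\le C\int|\Pi|^2|u|^{m-2}+C\int w^2|u|^m .
\]
b) With an absolute constant $C$, we have $E_4'+D_4\le C\|\Pi\|_{\infty,2}(E_4D_4)^{1/2}$.\\
c) If $m\ge4$ and $\|F\|_{m/2}\le C\|u\|_m^2$, then $\int|F|^2|u|^{m-2}\le C\|F\|_{\infty,4}E_m^{3/4}D_m^{1/4}$.
\end{lemma}

\begin{proof}
a) We test \eqref{NS} with $|u|^{m-2}u$ and drop the nonnegative contribution of the vertical viscosity. By Proposition \ref{pressure}a), only horizontal integrations by parts are needed in the pressure term:
\begin{align*}
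\frac1mE_m'+D_m&\le\int\pi\,\divH(|u|^{m-2}v)+\int S\cdot\nabla_H(|u|^{m-2}w)+2\int(v\cdot\nabla_Hw)|u|^{m-2}w\\
&\le C\int\big(|\Pi|+|w||u|\big)|u|^{m-2}|\nabla_Hu| .
\end{align*}
Young's inequality gives the assertion.

b) Ladyzhenskaya's inequality for fixed $z$ and Proposition \ref{pressure}b) give
\[
\|\Pi\|_4^2\le C\|\Pi\|_{\infty,2}\|\nabla_H\Pi\|_2\le C\|\Pi\|_{\infty,2}D_4^{1/2}.
\]
The first integral in a) is at most $\|\Pi\|_4^2E_4^{1/2}$. For the second one we use \eqref{wterm} with $n=4$ and $\|w\|_{\infty,4}^2\le\|\Pi\|_{\infty,2}$.

c) Define $c$ by $(m-2)/c=3/4-2/m$. The integral is at most $\|F\|_{\infty,4}\|F\|_{m/2}\|u\|_{m,c}^{m-2}$, and \eqref{umc} applies.
\end{proof}

On the whole space we recover a differential inequality which is familiar from the isotropic case, cf.\ Beir\~ao da Veiga \cite{Bei87}.

\begin{proposition}\label{closed}
Let $\Omega=\R^3$ and $3\le m<\infty$. Then
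\[
E_m'+D_m\le CE_m^{1-1/m}D_m^{3/m}.
\]
\end{proposition}

\begin{proof}
We omit the index $m$ and bound the two integrals in Lemma \ref{basic}a). Lemma \ref{aniso}c) and \eqref{gradw} give $\|w\|_{\infty,m}^m\le C(ED)^{1/2}$. By \eqref{wterm} with $n=m$, the second integral has the required bound.

Let $3\le m\le4$. Proposition \ref{pressure}b) and H\"older's inequality yield
\begin{equation}\label{gradPi}
\|\Pi\|_{m/2}\le CE^{2/m},\qquad\|\nabla\Pi\|_{m/2}\le CE^{2/m}(D/E)^{1/2}.
\end{equation}
The first integral is at most $\|\Pi\|_m^2E^{1-2/m}$, and the claim follows from the Gagliardo--Nirenberg inequality $\|\Pi\|_m\le C\|\Pi\|_{m/2}^{1-3/m}\|\nabla\Pi\|_{m/2}^{3/m}$.

Let $m>4$. In Proposition \ref{pressure}c) we have $\|\nabla\Pi^\sharp\|_2^2\le C\lambda^{4-m}D$. By \eqref{trace} and Lemma \ref{basic}c),
\[
\int|\Pi|^2|u|^{m-2}\le C\lambda^2E+C\lambda^{2-m/2}(ED)^{3/4}.
\]
It remains to choose $\lambda^{m/2}=D^{3/4}E^{-1/4}$.
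\end{proof}

We next show that each of our hypotheses controls the quantity
\[
M(T):=\sup_{t<T}E_4(t)+\int_0^TD_4\,dt .
\]

\begin{proposition}\label{L4}
There are absolute constants $\ve_0,C_0>0$ such that $M(T)<\infty$ for finite $T\le T^*$ in each of the following cases.\\
a) $\Omega=\R^3$ and $\|a\|_3\le\ve_0$. In this case $\|u(t)\|_3$ is nonincreasing.\\
b) $\Omega=\R^3$ and $u\in L^q(0,T;L^p)$, where $3<p<\infty$ and $2/q+3/p=1$.\\
c) $\Omega=\Omega_h$ and \eqref{layer} holds.\\
In the cases a) and c), $M(T)$ is bounded in terms of $a$ and $\Omega$ alone.
\end{proposition}

\begin{proof}
a) For $m=3$, Proposition \ref{closed} reads $E_3'+D_3\le C\|u\|_3^2D_3$. If $\ve_0$ is small, a continuity argument gives $E_3'+D_3/2\le0$ on $[0,T^*)$. By Lemma \ref{aniso}c), Sobolev's inequality and \eqref{gradPi},
\[
\|\Pi\|_{\infty,2}^2\le2\|\Pi\|_3\|\partial_z\Pi\|_{3/2}\le C\|\nabla\Pi\|_{3/2}^2\le C\|u\|_3D_3 .
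\]
Hence $\int_0^T\|\Pi\|_{\infty,2}^2\,dt\le C\ve_0^4$. Lemma \ref{basic}b) and Gronwall's inequality give $M(T)\le C\|a\|_4^4$.

b) It suffices to argue on $[T/2,T)$. We treat the two integrals in Lemma \ref{basic}a), with $m=4$, in turn.

\noindent{\it Step 1: The pressure term.} We claim that
\begin{equation}\label{claim}
\int|\Pi|^2|u|^2\le C\|\Pi\|_{p/2}E_4^{1-3/p}D_4^{3/p}.
\end{equation}
Recall that $\|\Pi\|_2\le CE_4^{1/2}$ and $\|\Pi\|_6\le C\|\nabla\Pi\|_2\le CD_4^{1/2}$. For $p\ge6$ the claim follows from H\"older's inequality
\[
\|\Pi\|_4^2\le\|\Pi\|_{p/2}\|\Pi\|_2^{1-6/p}\|\Pi\|_6^{6/p}.
\]
For $3<p<6$ we put
\[
r:=\frac{6p}{p+6},\qquad\sigma:=2r-2\in(2,4),\qquad\tau:=\frac{6-p}{4p}=\frac{1-\sigma/4}r,\qquad\vartheta:=\frac{2p}{5p-6}.
\]
H\"older's inequality and Lemma \ref{aniso}c) give
\[
\|\Pi\|_{4,2p/3}\le\|\Pi\|_\sigma^{\sigma/4}\|\Pi\|_{\infty,r}^{1-\sigma/4}\le C\|\Pi\|_\sigma^{1-\tau}\|\nabla\Pi\|_2^\tau,\qquad
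\|\Pi\|_\sigma\le\|\Pi\|_{p/2}^\vartheta\|\Pi\|_6^{1-\vartheta}.
\]
Since $\vartheta(1-\tau)=1/2$, it follows that $\|\Pi\|_{4,2p/3}^2\le C\|\Pi\|_{p/2}D_4^{1/2}$. The integral in \eqref{claim} is at most $\|\Pi\|_{4,2p/3}^2\|u\|_{4,q}^2$, and $\|u\|_{4,q}^2\le CE_4^{1-3/p}D_4^{3/p-1/2}$ by \eqref{umc}. This proves \eqref{claim}.

\noindent{\it Step 2: The vertical velocity.} By Proposition \ref{pressure}a),
\begin{equation}\label{weq}
\partial_tw-\Delta_\nu w=\divH(wv-S).
\end{equation}
Write $w=w_1+w_2$ with $w_1:=e^{t\Delta_\nu}a_3$. By \eqref{maxreg}, we have $\nabla_Hw_2\in L^{q/2}(0,T;L^{p/2})$. For $s:=\max\{2,p/2\}$ we have $\|\nabla_Hw_1\|_s\le Ct^{-1/2}\|a\|_s$, and $(p-2)s/(s-1)$ lies in $[2,p]$.

Put $n:=p-1>2$. Using $\partial_zw=-\divH v$ and integrating by parts, we find
\[
\partial_z\int_{\R^2}|w|^n=n(n-1)\int_{\R^2}|w|^{n-2}\,v\cdot\nabla_Hw .
\]
For $t\ge T/2$, H\"older's inequality and \eqref{energy} therefore give
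\[
\|w\|_{\infty,n}^n\le C\int|u|^{p-2}|\nabla_Hw|\le C(a,T)\big(1+\|u\|_p+\|\nabla_Hw_2\|_{p/2}^{1/2}\big)^p .
\]
Since $2p/(n-2)=q$, the function $\|w\|_{\infty,n}^{2n/(n-2)}$ is integrable over $(T/2,T)$.

Combining \eqref{claim} and \eqref{wterm} with Young's inequality, we arrive at
\[
E_4'+\tfrac12D_4\le C\big(\|u\|_p^q+\|w\|_{\infty,n}^{2n/(n-2)}\big)E_4 ,
\]
and Gronwall's inequality applies.

c) Lemma \ref{basic}b), Proposition \ref{pressure}d) and \eqref{energy} yield absolute constants $C_0,C_1$ such that
\[
E_4'+\tfrac34D_4\le C_1(hE_4)^{1/2}D_4+2C_0h^{-2}\|a\|_2^2\|\nabla_Hu\|_2^2E_4 .
\]
As long as $C_1(hE_4)^{1/2}\le1/4$, it follows from \eqref{energy} and \eqref{layer} that
\[
E_4(t)+\frac12\int_0^tD_4\,ds\le\|a\|_4^4\exp\big(C_0h^{-2}\|a\|_2^4\big)\le\ve_0/h .
\]
If $\ve_0<(4C_1)^{-2}$, this bound holds on all of $[0,T^*)$ by continuity.
\end{proof}

\section{$H^2$- a priori bounds and global well-posedness}\label{sec6}
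Our main result is the following.

\begin{theorem}\label{main}
Let $\nu\ge0$, let $a\in H^2(\Omega)^3$ be divergence free, and let $u$ be the strong solution of \eqref{NS} on its maximal interval $[0,T^*)$. There are positive constants $\ve_0$, $C_0$ and $c_p$, independent of $\nu$, $h$ and $a$, with the following properties.\\
a) If $\Omega=\R^3$ and $\|a\|_3\le\ve_0$, then $T^*=\infty$ and $\|u(t)\|_3$ is nonincreasing.\\
b) Let $\Omega=\R^3$, $T^*<\infty$, $3<p\le\infty$ and $2/q+3/p=1$. Then
\[
\int_0^{T^*}\|u(t)\|_p^q\,dt=\infty .
\]
If $p<\infty$, then also $\|u(t)\|_p\ge c_p(T^*-t)^{-1/q}$ for all $t<T^*$.\\
c) If $\Omega=\Omega_h$ and \eqref{layer} holds, then $T^*=\infty$.\\
In the cases a) and c), $\|u(t)\|_{H^2}$ is bounded on bounded time intervals, uniformly in $\nu\ge0$.
\end{theorem}

By Proposition \ref{L4}, the main task is to show that $M(T)<\infty$ implies $T<T^*$. The force $\nabla_H\pi_1$ will be removed with the help of the next lemma. What matters is that neither the constant $K$ nor the function $\Psi$ depends on the drift $b$.

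\begin{lemma}\label{corrector}
Let $T\le T^*$ be finite, and assume that $M(T)+\sup_{t<T}\|u(t)\|_{12}\le N$. Then there exist $K>0$ and $\Psi\in L^2(0,T)$, both bounded in terms of $N$, $T$ and $\Omega$, with the following property. For every continuous $b:[0,T]\to\R^2$, the solution of
\[
\partial_t\psi+b(t)\cdot\nabla_H\psi-\Delta_\nu\psi=-\nabla_H\pi_1,\qquad\psi(0)=0,
\]
satisfies $\|\psi(t)\|_2+\|\psi(t)\|_\infty\le K$ and
\[
\|\nabla\psi(t)\|_{H^1}+\|\nabla\psi(t)\|_{\infty,4}\le\Psi(t),\qquad 0<t<T .
\]
\end{lemma}

\begin{proof}
We have
\[
\psi(t)=-\int_0^t\mathcal T_{s,t}\nabla_He^{(t-s)\Delta_\nu}\pi_1(s)\,ds,
\]
where $\mathcal T_{s,t}$ is the horizontal translation by $\int_s^tb$. Proposition \ref{pressure}b) shows that $\pi_1$ is bounded in $L^2(0,T;H^1)$ and in $L^\infty(0,T;L^6)$. The first of these bounds controls $\|\psi(t)\|_2$. By Lemma \ref{aniso}c) we have $\|\pi_1\|_{\infty,4}^4\le C\|\pi_1\|_6^3\|\pi_1\|_{H^1}$, so that $\|\pi_1\|_{\infty,4}$ is bounded in $L^8(0,T)$. The two dimensional heat kernel estimate gives
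\[
\|\psi(t)\|_\infty\le C\int_0^t(t-s)^{-3/4}\|\pi_1(s)\|_{\infty,4}\,ds,
\]
and the right hand side is bounded because $\frac34\cdot\frac87<1$.

Next, $|\hat\pi_1|\le|k_H|^2|k|^{-2}|\widehat{v\otimes v}|$, and the symbol of $\mathcal T_{s,t}$ has modulus one. Hence
\[
(|k|+|k|^2)|\hat\psi(t,k)|\le\int_0^t|k_H|^2e^{-(t-s)|k_H|^2}(1+|k_H|)\big|\widehat{v\otimes v}(s,k)\big|\,ds=:\beta(t,k).
\]
The function $\beta$ does not depend on $b$. Young's inequality for convolutions in $t$ and Plancherel's theorem give
\[
\int_0^T\|\beta(t,\cdot)\|_{L^2}^2\,dt\le C\int_0^T(E_4+D_4)\,dt .
\]
In view of \eqref{trace}, we may take $\Psi(t):=C\|\beta(t,\cdot)\|_{L^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In Steps 1--6 we assume that $T\le T^*$ is finite and that $M(T)<\infty$. Constants may depend on $T$, $M(T)$, $\|a\|_{H^2}$ and $\Omega$.

\vspace{.2cm}\noindent
{\it Step 1: Bounds for $u$ in $L^\infty(L^m)$.}\\
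Let $4\le m<\infty$. Lemma \ref{basic}a) and c), together with \eqref{wterm} for $n=8$, give
\[
E_m'+D_m\le C\|\Pi\|_{\infty,4}E_m^{3/4}D_m^{1/4}\le D_m+C\|\Pi\|_{\infty,4}^{4/3}E_m .
\]
By \eqref{trace} and Proposition \ref{pressure}b), we have $\|\Pi\|_{\infty,4}^2\le C(E_4+D_4)$, which is integrable. Gronwall's inequality and \eqref{energy} yield
\begin{equation}\label{Lm}
\sup_{t<T}\|u(t)\|_m\le C_m,\qquad2\le m<\infty .
\end{equation}
In particular, Lemma \ref{corrector} applies.

\vspace{.2cm}\noindent
{\it Step 2: Bounds for $w$ and $\pi_2$.}\\
By Lemma \ref{aniso}c), \eqref{gradw} and \eqref{Lm},
\begin{equation}\label{wbound}
\|w\|_{\infty,r}^r\le C_r(1+\|\nabla_Hu\|_2)\in L^2(0,T),\qquad2\le r<\infty .
\end{equation}
In \eqref{weq}, the function $wv-S$ is bounded in $L^\infty(0,T;L^6)$, and $\|\nabla_Ha_3\|_6\le C\|a\|_{H^2}$. Hence \eqref{maxreg} shows that $\nabla_Hw$ is bounded in $L^6(0,T;L^6)$. Proposition \ref{pressure} and the embedding $W^{1,4}\hookrightarrow L^\infty$ now give
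\begin{equation}\label{pi2}
\|\pi_2\|_2+\|\pi_2\|_\infty\le C\big(\|u\|_4^2+\|u\|_8^2+\|v\|_{12}\|\nabla_Hw\|_6\big)\in L^6(0,T).
\end{equation}

\vspace{.2cm}\noindent
{\it Step 3: Exponential bounds in moving frames.}\\
Let $\alpha:[0,T]\to[1,\infty)$ be absolutely continuous. It will be chosen at the end of this step, and the constants in this step do not depend on it. For $\xi\in\R^2$, let $\psi_\xi$ be the function from Lemma \ref{corrector} with $b(t)=\alpha(t)\xi$. We set
\[
\theta_\xi:=\xi\cdot(v-\psi_\xi),\qquad g_\xi:=(e^{\theta_\xi/2}-1)_+,\qquad d_\xi:=|v-\alpha\xi|,
\]
and we omit the index $\xi$ when it is fixed. The pressure $\pi_1$ cancels in the equation for $\theta$:
\begin{equation}\label{theta}
(\partial_t+u\cdot\nabla-\Delta_\nu)\theta=-\xi\cdot\nabla_H\pi_2-\xi\cdot\big((v-\alpha\xi)\cdot\nabla_H\psi+w\partial_z\psi\big).
\end{equation}
The function $\Phi(\theta):=(e^{\theta/2}-1)_+^2=g^2$ is convex with a locally Lipschitz derivative, and
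\[
\Phi'(\theta)=g+g^2,\qquad\Phi''(\theta)\le2+2g^2,\qquad\Phi''(\theta)|\nabla_H\theta|^2\ge2|\nabla_Hg|^2 .
\]
On $[0,T']$ with $T'<T$, the function $\theta$ is bounded and belongs to $L^2(H^2)\cap H^1(L^2)$. We may thus test \eqref{theta} with $\Phi'(\theta)$. We integrate by parts in the term containing $\pi_2$ and use Young's inequality, which takes up half of the horizontal dissipation. The result is
\[
\frac d{dt}\|g\|_2^2+\|\nabla_Hg\|_2^2\le|\xi|^2\int\pi_2^2(1+g^2)+|\xi|\int(d+|w|)|\nabla\psi|(g+g^2).
\]
Introduce the set
\[
B_\xi(t):=\big\{d_\xi^2>16(K+1)\alpha|\xi|\big\}\subset\Omega .
\]
We divide the right hand side above into five terms:
\begin{gather*}
I_1:=|\xi|^2\int\pi_2^2(1+g^2),\qquad I_2:=|\xi|\int(d+|w|)|\nabla\psi|g,\qquad I_3:=|\xi|\int|w||\nabla\psi|g^2,\\
I_4:=|\xi|\int_{\Omega\setminus B_\xi}d\,|\nabla\psi|g^2,\qquad I_5:=|\xi|\int_{B_\xi}d\,|\nabla\psi|g^2 .
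\end{gather*}
Clearly $I_1\le|\xi|^2(\|\pi_2\|_2^2+\|\pi_2\|_\infty^2\|g\|_2^2)$. By \eqref{Lm},
\[
I_2\le|\xi|\big(2\|u\|_3\|\nabla\psi\|_6+\alpha|\xi|\|\nabla\psi\|_2\big)\|g\|_2\le C\alpha(1+|\xi|^2)\Psi\,(1+\|g\|_2^2).
\]
Lemma \ref{aniso}b) with $r=3$ gives
\[
I_3\le\tfrac14\|\nabla_Hg\|_2^2+C\big(|\xi|\,\|w\|_{\infty,12}\Psi\big)^{3/2}\|g\|_2^2 .
\]
Outside $B_\xi$ we have $|\xi|d\le C\alpha^{1/2}|\xi|^{3/2}$. Hence Lemma \ref{aniso}b) with $r=4$ gives
\[
I_4\le\tfrac14\|\nabla_Hg\|_2^2+C\alpha^{2/3}|\xi|^2\Psi^{4/3}\|g\|_2^2 .
\]
Altogether,
\begin{equation}\label{gxi}
\frac d{dt}\|g_\xi\|_2^2+\frac12\|\nabla_Hg_\xi\|_2^2\le\kappa\,\alpha\,(1+|\xi|^2)\big(1+\|g_\xi\|_2^2\big)+I_5(\xi),
\end{equation}
where, with a constant $C\ge1$,
\[
\kappa(t):=C\big(1+\|\pi_2\|_2^2+\|\pi_2\|_\infty^2+\|w\|_{\infty,12}^6+\Psi^2\big).
\]
By \eqref{wbound}, \eqref{pi2} and Lemma \ref{corrector}, the function $\kappa$ is integrable over $(0,T)$. It depends neither on $\xi$ nor on $\alpha$. We may therefore define
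\begin{equation}\label{alpha}
\alpha(t):=\exp\Big(2\int_0^t\kappa\,ds\Big).
\end{equation}
Then $1\le\alpha\le\alpha(T)\le C$, and from now on powers of $\alpha$ are absorbed into the constants.

\vspace{.2cm}\noindent
{\it Step 4: Concentration on the frames with $\alpha\xi$ close to $v$.}\\
We put $\rho_\xi(t):=e^{-\alpha(t)|\xi|^2/2}$ and
\[
G:=\Big(\int_{\R^2}g_\xi^2\rho_\xi\,d\xi\Big)^{1/2},\qquad Z:=\|G\|_2^2,\qquad\mathcal D:=\int_{\R^2}\|\nabla_Hg_\xi\|_2^2\,\rho_\xi\,d\xi .
\]
The Cauchy--Schwarz inequality shows that $\|\nabla_HG\|_2^2\le\mathcal D$. Completing the square and using $|\psi_\xi|\le K$, we obtain the pointwise bound
\begin{equation}\label{square}
\Big|\log\big(e^{\theta_\xi}\rho_\xi\big)-\frac{|v|^2-d_\xi^2}{2\alpha}\Big|\le K|\xi| .
\end{equation}

Fix a point of $\Omega$ and a time. The set of all $\xi$ with $d_\xi\le1$ is a disc of radius $1/\alpha$, on which $|\xi|\le|v|/\alpha+1$. We integrate the lower bound for $e^{\theta_\xi}\rho_\xi$ from \eqref{square} over this disc. Since $e^{\theta_\xi}\le2+2g_\xi^2$, this gives
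\begin{equation}\label{lower}
\exp\Big(\frac{|v|^2}{2\alpha}-\frac{K|v|}\alpha\Big)\le C\int_{\R^2}e^{\theta_\xi}\rho_\xi\,d\xi\le C(1+G^2).
\end{equation}
For arbitrary $\xi$ we have
\[
\frac{K|v|}\alpha\le K|\xi|+\frac{Kd_\xi}\alpha\le K|\xi|+K^2+\frac{d_\xi^2}{4\alpha}.
\]
The upper bound in \eqref{square} and \eqref{lower} therefore imply
\[
g_\xi^2\rho_\xi\le e^{\theta_\xi}\rho_\xi\le C(1+G^2)\exp\Big(2K|\xi|-\frac{d_\xi^2}{4\alpha}\Big).
\]
On $B_\xi$ the last exponent is at most $-2|\xi|-d_\xi^2/(8\alpha)$. Consequently,
\[
d_\xi\,g_\xi\,\rho_\xi^{1/2}\le C(1+G)e^{-|\xi|}\qquad\text{on }B_\xi .
\]
We insert this into $I_5$ and use
\[
\int(1+G)|\nabla\psi_\xi|g_\xi\le\big(\|\nabla\psi_\xi\|_2+\|\nabla\psi_\xi\|_{\infty,4}\|G\|_{2,4}\big)\|g_\xi\|_2 .
\]
By Lemma \ref{aniso}a) and the Cauchy--Schwarz inequality in $\xi$, it follows that
\begin{equation}\label{tail}
\begin{aligned}
\int_{\R^2}I_5(\xi)\rho_\xi\,d\xi&\le C\Psi\,(1+\|G\|_{2,4})\int_{\R^2}|\xi|e^{-|\xi|}\rho_\xi^{1/2}\|g_\xi\|_2\,d\xi\\
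&\le C\Psi\,\big(1+Z^{1/4}\mathcal D^{1/4}\big)Z^{1/2}\le\tfrac12\mathcal D+C\kappa\,(1+Z).
\end{aligned}
\end{equation}

\vspace{.2cm}\noindent
{\it Step 5: The Gaussian bound for $v$.}\\
We multiply \eqref{gxi} by $\rho_\xi$ and integrate over $\xi\in\R^2$. This is legitimate on $[0,T']$ for every $T'<T$. Indeed, there $|\theta_\xi|\le C(T')|\xi|$, so that the time integrals of all terms in \eqref{gxi} grow at most exponentially in $|\xi|$.

By \eqref{alpha} we have $\partial_t\rho_\xi=-\kappa\alpha|\xi|^2\rho_\xi$, which cancels the term $\kappa\alpha|\xi|^2\|g_\xi\|_2^2$. Together with \eqref{tail}, this gives
\[
Z'\le C\kappa\,(1+Z).
\]
At $t=0$ we have $\psi_\xi=0$ and $\alpha=1$, so that
\[
Z(0)\le\|a\|_2^2\int_{\R^2}|\xi|^2e^{|\xi|\|a\|_\infty-|\xi|^2/2}\,d\xi\le C .
\]
Hence $Z\le C$ on $[0,T)$. Put $\gamma:=1/(4\alpha(T))$. By \eqref{lower} there is $\lambda_0\ge4K$ such that $e^{\gamma|v|^2}\le CG^2$ wherever $|v|>\lambda_0$. We conclude that
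\begin{equation}\label{gauss}
\sup_{t<T}\int_{\{|v|>\lambda_0\}}e^{\gamma|v|^2}\le C .
\end{equation}

\vspace{.2cm}\noindent
{\it Step 6: Bounds for $\partial_zu$ in $L^\infty(L^2)$ and for $u$ in $L^\infty(H^2)$.}\\
Put $Y:=e+\|\partial_zu\|_2^2$, and let $f_\lambda:=(|v|-\lambda)_+$ for $\lambda\ge\lambda_0$. By \eqref{gauss} we have $\|f_\lambda\|_6^6\le Ce^{-\gamma\lambda^2/2}$, and Lemma \ref{aniso}c) yields
\[
\|f_\lambda\|_{\infty,4}^4\le Ce^{-\gamma\lambda^2/4}\,Y^{1/2}.
\]
We insert $|u|^2\le2\lambda^2+2f_\lambda^2+w^2$ into \eqref{dz} and apply Lemma \ref{aniso}b) with $r=2$. For almost every $t$ and all $\lambda\ge\lambda_0$, this gives
\[
Y'\le C\big(\lambda^2+e^{-\gamma\lambda^2/4}Y^{1/2}+\|w\|_{\infty,4}^4\big)Y .
\]
With the choice $\lambda^2=\lambda_0^2+2\gamma^{-1}\log Y(t)$ we arrive at\[
Y'\le C\big(\log Y+\|w\|_{\infty,4}^4\big)Y .
\]
By \eqref{wbound} and Gronwall's inequality applied to $\log Y$, the function $Y$ is bounded on $[0,T)$. So is $\|u\|_{\infty,4}^4\le C\|u\|_6^3Y^{1/2}$. Proposition \ref{local} now shows that $T<T^*$, and it bounds $\sup_{t\le T}\|u(t)\|_{H^2}$ in terms of $T$, $M(T)$, $\|a\|_{H^2}$ and $\Omega$.

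\vspace{.2cm}\noindent
{\it Step 7: Global existence and the blow-up criteria.}\\
Suppose that $T^*<\infty$. Steps 1--6 show that $M(T^*)=\infty$. Proposition \ref{L4} therefore implies a), c) and the first assertion of b) for $p<\infty$. The case $p=\infty$ is contained in Proposition \ref{local}. In a) and c) the bound for $M(T)$ is independent of $\nu$, and hence so is the $H^2$-bound.

Finally, let $\Omega=\R^3$, $T^*<\infty$ and $3<p<\infty$. Proposition \ref{closed} and Young's inequality give $E_p'\le CE_p^{1+2/(p-3)}$ with $C$ depending only on $p$. Since $q=2p/(p-3)$, this means that
\[
\frac d{dt}\|u\|_p^{-q}\ge-C .
\]
By what we have just proved, $\|u(s)\|_p$ tends to infinity along a sequence $s\to T^*$. Integrating from $t$ to $s$ and passing to the limit, we obtain $\|u(t)\|_p^{-q}\le C(T^*-t)$.
\end{proof}

\begin{remarks}
a) Since $\dot H^{1/2}(\R^3)\hookrightarrow L^3(\R^3)$ and $\|a\|_3^3\le\|a\|_2^2\|a\|_\infty$, the smallness conditions of Fujita and Kato \cite{FuKa64} and of Leray \cite{Ler34} also suffice for all $\nu\ge0$. If the horizontal viscosity is $\mu>0$, the condition in Theorem \ref{main}a) becomes $\|a\|_3\le\ve_0\mu$.\\
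b) Let $u_0=(v_0,w_0)$ be any divergence free $H^2$-profile, and let $\ve\le1$. On $\R^3$, the data \eqref{thin} generate global solutions as soon as $\ve\|u_0\|_3^3\le\ve_0^3$. If $u_0$ is defined on $\Omega_1$, then they generate global solutions on $\Omega_\ve$ as soon as
\[
\ve^2\|u_0\|_4^4\exp\big(C_0\|u_0\|_2^4\big)\le\ve_0 .
\]
c) In the cases a) and c) of Theorem \ref{main}, denote the solution by $u^\nu$. The uniform $H^2$-bound and the argument leading to \eqref{diff} give $\sup_{t\le T}\|u^\nu(t)-u^0(t)\|_2\le C\nu$ for every finite $T$.\\
d) For data which vary slowly in $z$, the norms used in \cite{CDGG00,Pai05,ChZh07} may be small while the $L^3$-norm is large. Theorem \ref{main}a) thus does not contain those results. We also do not know whether the endpoint criterion $u\in L^\infty(0,T;L^3)$ of Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS03} holds for $\nu=0$ without smallness.
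\end{remarks}

\begin{thebibliography}{99}

\bibitem{Bei87} H. Beir\~ao da Veiga, Existence and asymptotic behavior for strong solutions of the Navier--Stokes equations in the whole space. \emph{Indiana Univ. Math. J.} 36 (1987), 149--166.

\bibitem{CLT16} C. Cao, J. Li, E. S. Titi, Global well-posedness of the three-dimensional primitive equations with only horizontal viscosity and diffusion. \emph{Comm. Pure Appl. Math.} 69 (2016), 1492--1531.

\bibitem{CLT17} C. Cao, J. Li, E. S. Titi, Strong solutions to the 3D primitive equations with only horizontal dissipation: near $H^1$ initial data. \emph{J. Funct. Anal.} 272 (2017), 4606--4641.

\bibitem{CaTi07} C. Cao, E. S. Titi, Global well-posedness of the three-dimensional viscous primitive equations of large scale ocean and atmosphere dynamics. \emph{Ann. of Math.} 166 (2007), 245--267.

\bibitem{CaWu13} C. Cao, J. Wu, Global regularity for the two-dimensional anisotropic Boussinesq equations with vertical dissipation. \emph{Arch. Ration. Mech. Anal.} 208 (2013), 985--1004.

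\bibitem{CDGG00} J.-Y. Chemin, B. Desjardins, I. Gallagher, E. Grenier, Fluids with anisotropic viscosity. \emph{M2AN Math. Model. Numer. Anal.} 34 (2000), 315--335.

\bibitem{ChZh07} J.-Y. Chemin, P. Zhang, On the global wellposedness to the 3-D incompressible anisotropic Navier--Stokes equations. \emph{Comm. Math. Phys.} 272 (2007), 529--566.

\bibitem{deL65} K. de Leeuw, On $L_p$ multipliers. \emph{Ann. of Math.} 81 (1965), 364--379.

\bibitem{ESS03} L. Escauriaza, G. Seregin, V. \v{S}ver\'ak, $L_{3,\infty}$-solutions of the Navier--Stokes equations and backward uniqueness. \emph{Russian Math. Surveys} 58 (2003), 211--250.

\bibitem{FuKa64} H. Fujita, T. Kato, On the Navier--Stokes initial value problem I. \emph{Arch. Ration. Mech. Anal.} 16 (1964), 269--315.

\bibitem{FGHHKW23} K. Furukawa, Y. Giga, M. Hieber, A. Hussein, T. Kashiwabara, M. Wrona, The three limits of the hydrostatic approximation. arXiv:2312.03418.

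\bibitem{HiKa16} M. Hieber, T. Kashiwabara, Global strong well-posedness of the three dimensional primitive equations in $L^p$-spaces. \emph{Arch. Ration. Mech. Anal.} 221 (2016), 1077--1115.

\bibitem{HiPr97} M. Hieber, J. Pr\"uss, Heat kernels and maximal $L^p$-$L^q$ estimates for parabolic evolution equations. \emph{Comm. Partial Differential Equations} 22 (1997), 1647--1669.

\bibitem{Ift02} D. Iftimie, A uniqueness result for the Navier--Stokes equations with vanishing vertical viscosity. \emph{SIAM J. Math. Anal.} 33 (2002), 1483--1493.

\bibitem{Kas26} T. Kashiwabara, Single exponential $H^1$-upper bounds for the primitive equations. arXiv:2601.09183.

\bibitem{Kat84} T. Kato, Strong $L^p$-solutions of the Navier--Stokes equation in $\R^m$, with applications to weak solutions. \emph{Math. Z.} 187 (1984), 471--480.

\bibitem{Lad67} O. A. Ladyzhenskaya, Uniqueness and smoothness of generalized solutions of Navier--Stokes equations. \emph{Zap. Nauchn. Sem. LOMI} 5 (1967), 169--185.

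\bibitem{Ler34} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace. \emph{Acta Math.} 63 (1934), 193--248.

\bibitem{LiTi19} J. Li, E. S. Titi, The primitive equations as the small aspect ratio limit of the Navier--Stokes equations: rigorous justification of the hydrostatic approximation. \emph{J. Math. Pures Appl.} 124 (2019), 30--58.

\bibitem{LTY22} J. Li, E. S. Titi, G. Yuan, The primitive equations approximation of the anisotropic horizontally viscous 3D Navier--Stokes equations. \emph{J. Differential Equations} 306 (2022), 492--524.

\bibitem{LiTa26} Q. Lin, C. Tan, Global well-posedness for the 2D primitive equations with subcritical horizontal dissipation. arXiv:2610.04840.

\bibitem{LPZ20} Y. Liu, M. Paicu, P. Zhang, Global well-posedness of 3-D anisotropic Navier--Stokes system with small unidirectional derivative. \emph{Arch. Ration. Mech. Anal.} 238 (2020), 805--843.

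\bibitem{Pai05} M. Paicu, \'Equation anisotrope de Navier--Stokes dans des espaces critiques. \emph{Rev. Mat. Iberoamericana} 21 (2005), 179--235.

\bibitem{PaZh11} M. Paicu, P. Zhang, Global solutions to the 3-D incompressible anisotropic Navier--Stokes system in the critical spaces. \emph{Comm. Math. Phys.} 307 (2011), 713--759.

\bibitem{Pro59} G. Prodi, Un teorema di unicit\`a per le equazioni di Navier--Stokes. \emph{Ann. Mat. Pura Appl.} 48 (1959), 173--182.

\bibitem{Ser62} J. Serrin, On the interior regularity of weak solutions of the Navier--Stokes equations. \emph{Arch. Ration. Mech. Anal.} 9 (1962), 187--195.

\bibitem{WaZi26} Q. Wang, M. Ziane, Global well-posedness and persistence of $H^2$ regularity for the three-dimensional primitive equations with horizontal and topography-adapted thermal diffusion. arXiv:2610.14555.

\bibitem{Zvo74} A. K. Zvonkin, A transformation of the phase space of a diffusion process that removes the drift. \emph{Math. USSR-Sb.} 22 (1974), 129--149.

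\end{thebibliography}

\end{document}
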